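\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Logarithmic decoupling for the moment curve]{A logarithmic bound in $\ell^2$ decoupling\\ for the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, for every $k$, the $\ell^2$ decoupling constant of the moment curve in $\hat\R^k$ at the critical exponent $k(k+1)$ is bounded by a power of $\log(1/\delta)$. This was previously known for the parabola.
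\end{abstract}
\maketitle

\section{Introduction}

Bourgain, Demeter, and Guth \cite{BDG} proved $\ell^2$ decoupling for the moment curve with a loss of $\delta^{-\eps}$, and deduced the main conjecture in Vinogradov's mean value theorem. Guo, Li, Yung, and Zorin-Kranich \cite{GLYZ} later found a short bilinear proof, modelled on Wooley's work \cite{Woo}. In this article we replace the loss by a power of $\log(1/\delta)$.

Let $k\ge2$ and $\Gamma(\xi):=(\xi,\xi^2,\dots,\xi^k)$. We write $K:=k(k+1)/2$, so that the critical exponent is $p:=2K$. Logarithms are to base $2$. Let $\cP_b$ be the partition of $[0,1]$ into dyadic intervals of length $2^{-b}$. For an interval $J$ with center $c_J$, let $\mathcal U_J$ be the parallelepiped centered at $\Gamma(c_J)$ whose $i$-th side has length $|J|^i$ and direction $\partial^i\Gamma(c_J)$.

\begin{definition}
For $\delta\in(0,1)$, the \emph{decoupling constant} $\cD_k(\delta)$ is the least number such that
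\[
\Big\|\sum_J f_J\Big\|_p\le \cD_k(\delta)\Big(\sum_J\|f_J\|_p^2\Big)^{1/2}
\]
whenever $J$ ranges over $\cP_{\lceil\log(1/\delta)\rceil}$ and $\operatorname{supp}\widehat{f_J}\subseteq\mathcal U_J$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a finite constant $C_k$ such that
\[
\cD_k(\delta)\le C_k\bigl(\log(2/\delta)\bigr)^{C_k}\quad\text{for every }\delta\in(0,1).
\]
\end{theorem}

The usual passage to exponential sums \cite[Section 4]{BDG} gives the case $s=K$ of the next estimate. The other cases follow by H\"older's inequality.

\begin{corollary}
For $k\ge2$, $s\ge1$, $N\ge1$, and arbitrary complex coefficients,
\[
\int_{[0,1]^k}\Big|\sum_{n=1}^Na_n\exp(2\pi i\,x\cdot\Gamma(n))\Big|^{2s}dx
\lesssim_{k,s}(\log 2N)^{O_k(1)}(1+N^{s-K})\Big(\sum_{n=1}^N|a_n|^2\Big)^s.
\]
\end{corollary}

For $k=2$, Theorem~\ref{thm:main} is due to Guth, Maldague, and Wang \cite{GMW}. Du \cite{Du} recently obtained the exponent $1/6$, which is sharp by an example of Bourgain \cite{Bou}; see also \cite{LY} for exponential sums. For $k=3$, Schippa \cite{Sch} combined \cite{GMW} with the iteration of \cite{GLYZ} to obtain the bound $\exp(C\log(1/\delta)/\log\log(1/\delta))$. Our proof is by contradiction and does not give a value of $C_k$. We also do not decide whether $\cD_k(\delta)$ is bounded for $k\ge3$. Bourgain's example gives no obstruction there, since the singular series converges at the critical exponent.

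We assume that $\cD_k$ exceeds every power of the logarithm and study near extremizers. Section~\ref{sec:few} treats a range of scales over which the number of intervals grows by a factor $R$. The loss there is $R^{o(1)}$, even if the range is much longer than $\log R$. Moreover, large values can saturate the estimate only if the intervals branch at nearly the full rate. Section~\ref{sec:large} shows that they must then also interfere almost constructively. In that situation we prove an estimate whose loss does not accumulate with the number of scales. Section~\ref{sec:boot} combines these facts.

Several ingredients are borrowed. Lemma~\ref{lem:lower} alternates two cases of the lower degree decoupling step \cite[Lemma 3.8]{GLYZ}. The pruning of wave packets and the use of the high frequencies of the square function come from \cite{GMW}. A form of Lemma~\ref{lem:sector}, and a gain in additive energy for sparse subsets of the parabola, are also used in \cite[Section 3]{Du}. Decoupling for regular subsets of the parabola is studied in \cite{DF}. The appendix adapts the sum-product argument of Guth, Katz, and Zahl \cite{GKZ}. Section~\ref{sec:large} uses refined decoupling and cone decoupling, both with $\eps$ losses.

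\subsection*{Notation}
A \emph{family} of \emph{depth} $\ell$ is a subset $\cA\subseteq\cP_\ell$. For a \emph{scale} $b\le\ell$, let $\cA_b\subseteq\cP_b$ be the set of ancestors of its elements, and $N_b:=\#\cA_b$. The elements of $\cA_b$ and $\cA$ inside an interval $I$ form $\cA_b(I)$ and $\cA(I)$. Given $(F_J)_{J\in\cA}$, we write $F_I:=\sum_{J\in\cA(I)}F_J$ and $F:=F_{[0,1]}$.

We work with sequences of objects and suppress the index. A parameter $R\to\infty$ serves as the unit: $X\la Y$ means $X\le R^{o(1)}Y$, uniformly in the scales and intervals involved, and $X\approx Y$ means $X\la Y\la X$. We pass to subsequences without comment. A statement proved for each fixed value of a parameter also holds when that parameter tends to its limit slowly enough; we call this diagonalization.

\section{Wave packets and passage to bilinear estimates}

\subsection{Wave packets}
For $x\in\R^k$ let $Q_x(\xi):=x\cdot\Gamma'(\xi)$. Put $\|x\|_I:=|I|\sup_I|Q_x|$, and let $T_I$ be the unit ball of this norm. Then $|T_I|\sim|I|^{-K}$, and the polar body $T_I^\circ$ is comparable to $\mathcal U_I-\Gamma(c_I)$. A Schwartz function is \emph{adapted} to $I$ if its spectrum lies in $\Gamma(c_I)+CT_I^\circ$. Functions denoted by $F_I$ or $f_I$ are always adapted to $I$. Let $\Dec_{k,s}(\cA)$ be the least constant in
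\[
\|F\|_{2s}^2\le\Dec_{k,s}(\cA)\sum_{J\in\cA}\|F_J\|_{2s}^2 .
\]
The value of $C$ is immaterial for our bounds: one can split $\cA$ into $O(1)$ subfamilies and replace each interval by an ancestor of comparable length. Affine rescaling \cite[Lemma 2.3]{GLYZ} identifies $\cA_b(I)$, for $I\in\cA_a$, with a family of depth $b-a$. We call it a \emph{block} of $\cA$.

We use the weights
\[
\phi_I(x):=|T_I|^{-1}(1+\|x\|_I)^{-10k},\qquad w_b(x):=2^{-kb}(1+2^{-b}|x|)^{-10k}.
\]
Rescaling $\mathbb Z^k$ gives a lattice $Z_I$ of unit spacing for $\|\cdot\|_I$. Fix a partition of unity $(\chi_{I,z})_{z\in Z_I}$ by nonnegative functions with spectrum in $T_I^\circ$ that decay rapidly in $\|x-z\|_I$. Given $F_I$ and a dyadic number $A$, the \emph{packets of amplitude $A$} are the points $z\in Z_I$ with $A^2\le(|F_I|^2*\phi_I)(z)<4A^2$. Let $F_I^A$ be the sum of $\chi_{I,z}F_I$ over these points, and let $\rho_I^A$ be $|T_I|$ times their number. By the uncertainty principle, each summand is $O(A)$ and decays rapidly away from $z$. For $2\le q<\infty$ and a small constant $c$,
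\begin{equation}\label{eq:packets}
|F_I^A|\lesssim A,\qquad \|F_I^A\|_q^q\lesssim A^q\rho_I^A\lesssim\|F_I\|_q^q,\qquad
A^2\rho_I^A\lesssim\int_{|F_I|\ge cA}|F_I|^2 .
\end{equation}
Summing over amplitudes gives a decomposition $F_I=F_I^{\le A}+F_I^{>A}$ into adapted functions bounded by $|F_I|$, with
\begin{equation}\label{eq:prune}
|F_I^{\le A}|\lesssim A,\qquad \|F_I^{>A}\|_r^r\lesssim A^{r-q}\|F_I\|_q^q\quad(2\le r<q).
\end{equation}

By Minkowski's inequality, a near extremizer for $\Dec_{k,s}(\cA)$ can be localized to a ball of radius $2^{k\ell}$. Then only $O(\ell)$ dyadic values of $\|F_J\|_{2s}$ and of $|F|$ matter. Hence there are $\cA'\subseteq\cA$, functions $(F_J)_{J\in\cA'}$, and $\lambda>0$ with
\begin{equation}\label{eq:level}
\lambda^2|\{|F|\ge\lambda\}|^{1/s}\gtrsim\ell^{-C}\Dec_{k,s}(\cA)\,\#\cA'\max_J\|F_J\|_{2s}^2>0 .
\end{equation}

\subsection{Bilinear reduction and high frequencies}

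\begin{lemma}[Bilinear reduction]\label{lem:bilinear}
Suppose that $|F(x)|\ge\lambda$. Then either $|F_J(x)|\gtrsim\lambda$ for some $J\in\cA$, or there are a union $I_0$ of four consecutive intervals of some $\cP_a$, and two nonadjacent ones $I_1,I_2$ among them, such that $|F_{I_i}(x)|\gtrsim\lambda/\ell$ for $i=0,1,2$.
\end{lemma}
\begin{proof}
Start with $I_0=[0,1]$. Stop if two nonadjacent quarters of $I_0$ each contribute at least $|F_{I_0}(x)|/(10\ell)$. Otherwise some union of two adjacent quarters contributes at least $(1-1/(5\ell))|F_{I_0}(x)|$, and we take it as the new $I_0$. There are at most $\ell$ steps.
\end{proof}

Let $S_I:=\{\omega:\omega_2\in2\omega_1I\}$. For a given exponent $s>2$, we say that $F_I$ has \emph{type $(m,\tau)$} if $|F_I|^2\le h_I+\tau$ for a real function $h_I$ with spectrum in $S_I$ and $\|h_I\|_s\le m$. Such a bound survives decreasing $|F_I|$, and convolving $|F_I|^2$ with $w_b$ or $\phi_I$, up to constants.

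\begin{lemma}\label{lem:sector}
\textup{(a)} If each $F_J$, $J\in\cA(I)$, has type $(m,\tau)$ and $\|F_J\|_{2s}^2\le m$, then $F_I$ has type $\bigl(C\Dec_{k,s}(\cA(I))\,\#\cA(I)\,m,\ C\,\#\cA(I)\,\tau\bigr)$.

\textup{(b)} Let $I$ range over $N$ intervals of $\cP_b$, and let $h_I$ have spectrum in $S_{3I}$. With $s^*:=s/(s-1)$,
\[
\Big\|\sum h_I\Big\|_s\lesssim_\eps N^\eps\Big(\sum\|h_I\|_s^{s^*}\Big)^{1/s^*}.
\]
\end{lemma}
\begin{proof}
(a) The first two coordinates of a frequency of $F_J$ are $(\xi,\xi^2+O(|J|^2))$ with $\xi\in CJ$. So $F_J\overline{F_{J'}}$ has spectrum in $S_I$ if $\operatorname{dist}(J,J')\ge C'|J|$. The other terms of $|F_I|^2$ sum to $O(\sum|F_J|^2)$.

(b) The Fourier projections onto $S_{3I}$ are built from two Hilbert transforms, so they are uniformly bounded on $L^q$ for $2\le q<\infty$. The sets $S_{3I}$ overlap boundedly. Interpolate between orthogonality in $L^2$ and the triangle inequality in $L^q$ with $q$ large.
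\end{proof}

\subsection{Uniform families}\label{sec:uniform}
For $J\in\cA$ and $0\le t\le\log\#\cA$, let $b_J(t)$ be the first scale at which the ancestor of $J$ contains at most $2^{-t}\#\cA$ elements of $\cA$. Suppose that $t\le t'$, and that $b_J(t)=b$ and $b_J(t')=b'$ throughout a subfamily. By considering parents, we see that each ancestor of this subfamily at scale $b$ contains at most $2^{t'-t+1}$ of its ancestors at scale $b'$.

Call $\cA$ \emph{uniform} if $\#\cA_b(I)\la N_b/N_a$ for all $a\le b$ and $I\in\cA_a$. Suppose that $\ell\la1$ and $\#\cA\approx R$. Classify $J$ by the values $b_J(\frac iM\log\#\cA)$, $0\le i\le M$, where $M\to\infty$ slowly. There are $R^{o(1)}$ classes, and by the preceding remark every class with $\approx R$ elements is uniform. A subfamily with $\approx R$ elements of such a class is again uniform, with the same numbers $N_b$ up to $\approx$.

\section{Lower degree decoupling for families with few intervals}\label{sec:few}

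In this section all families have depth $\ell\la1$. A family is \emph{$\alpha$-dimensional} if $\#\cA_b(I)\la2^{\alpha(b-a)}$ for all $a\le b$ and $I\in\cA_a$. Every family is $1$-dimensional.

\begin{theorem}\label{thm:few}
There are numbers $\sigma(\alpha)\in(0,1/4]$ for $0<\alpha<1$ such that, with $\sigma(1):=0$, the following holds for all $k\ge2$. If $\cA$ is $\alpha$-dimensional and $\#\cA\la R$, then $\Dec_{k,K+\sigma(\alpha)}(\cA)\la1$.
\end{theorem}

\begin{definition}\label{def:extremal}
Let $s\ge3$ and $\eta\ge0$. A sequence $(\cA,F,\lambda,E)$ is \emph{extremal} with exponents $(s,\eta)$ if $\cA$ is uniform, $\#\cA\approx R$, and
\begin{enumerate}
\item[(E1)] $\Dec_{k,s}(\cA_b(I))\la(N_b/N_a)^\eta$ for all $a\le b$ and $I\in\cA_a$;
\item[(E2)] $\|F_J\|_{2s}^2\la R^{-1-\eta}$, $|F|\ge\lambda$ on $E$, and $\lambda^{2s}|E|\ga1$;
\item[(E3)] each $F_J$ has type $(m,\tau)$ with $m\la R^{-1-\eta}$ and $\tau\la(\lambda/R)^2$.
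\end{enumerate}
We allow $s$ to vary along the sequence and converge. Conditions on $s$ then refer to the limit.
\end{definition}

Let $\beta(u)$ be the first scale $b$ with $N_b\ge(\#\cA)^u$.

\begin{theorem}\label{thm:branch}
If a sequence is extremal with exponents $(K,0)$, then
\begin{equation}\label{eq:branch}
\beta(v)-\beta(u)=(v-u+o(1))\log R\qquad(0<u<v<1).
\end{equation}
\end{theorem}

Both theorems are proved in Section~\ref{sec:induction}.

\subsection{Operations on extremal sequences}
Put $G_b:=\sum_{I\in\cA_b}|F_I|^2*w_b$. This function is comparable to a constant $G_b(B)$ on each cube $B$ of side $2^b$, and $|F|^2\lesssim N_bG_b$. By (E1) and Lemma~\ref{lem:sector}(a), for $I\in\cA_b$ we have $\|F_I\|_{2s}^2\la N_b^{-1-\eta}$, and $F_I$ has type $(N_b^{-1-\eta},\lambda^2/(RN_b))$ up to factors $R^{o(1)}$. By Lemma~\ref{lem:sector}(b),
\begin{equation}\label{eq:high}
G_b\le h+R^{-1+o(1)}\lambda^2,\qquad\|h\|_s^s\la N_b^{-1}.
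\end{equation}
Let $\Omega_b$ be the union of the dyadic cubes of side $2^b$ that meet $E$. There $G_b\gtrsim\lambda^2/N_b$, so
\begin{equation}\label{eq:high2}
\int_{\Omega_b}G_b^s\la N_b^{-1}\qquad\text{if }N_b\la R^{1/2}.
\end{equation}

The following operations preserve extremality, after rescaling, normalizing, and taking the new cardinality as the unit. We use them only when that cardinality is at least a fixed power of $R$.

\emph{Truncation} replaces $\cA$ by $\cA_b$. It is justified by the preceding remarks.

\emph{Restriction} replaces $\cA$ by $\cA(I)$ for a suitable $I\in\cA_a$, where $a$ is given. To find $I$, decompose the functions $F_I$ by amplitude. Amplitudes below $c\lambda/N_a$ contribute at most $\lambda/4$ to $F$. By orthogonality and \eqref{eq:prune} with $r=2$, those above $R\lambda$ contribute more than $\lambda/4$ only on a negligible part of $E$. Pigeonholing and (E1) give $I$ and $A\gtrsim\lambda/N_a$ with $A^{2s}\rho_I^A\ga N_a^{-s(1+\eta)}\ga\|F_I\|_{2s}^{2s}$. Thus the region $|F_I|\ge R^\eps A$ is negligible in the last integral in \eqref{eq:packets}, and $|\{|F_I|\ge cA\}|\ga\rho_I^A$. We take $cA$ as the new level.

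\emph{Bilinear reduction} applies Lemma~\ref{lem:bilinear} on $E$. Since $\sum_{I\in\cA_a}\|F_I\|_{2s}^{2s}\la N_a^{1-s}$, only scales with $N_a\approx1$ matter. Pigeonhole $a,I_0,I_1,I_2$, and rescale $I_0$ to $[0,1]$. The resulting sequence is called \emph{bilinear}: it has $\operatorname{dist}(I_1,I_2)\ge1/4$, and the functions $F_i:=F_{I_i}$ satisfy $|F_1|,|F_2|\ge\lambda$ on $E$.

For $I\in\cA_b(I_1)$ and $I'\in\cA_b(I_2)$, the $O(2^{-b})$-neighborhoods of $\Gamma(c_I)+\Gamma(c_{I'})$ overlap boundedly. Hence, for every cube $B$ of side $2^b$,
\begin{equation}\label{eq:L4}
\int_B|F_1F_2|^2\lesssim|B|\,G_b(B)^2 .
\end{equation}

The \emph{profile} of a sequence is the right continuous nondecreasing function $H$ that equals $\lim\log_RN_{\lfloor t\ell\rfloor}$ at its continuity points $t\in(0,1)$, vanishes for $t<0$, and equals $1$ for $t\ge1$. The sequence is \emph{linear} if $H(t)=t$ on $[0,1]$. Its \emph{slope} is $\lim(\log R)/\ell\in[0,1]$.

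\subsection{Using decoupling of degree $k-1$}
Consider, for a fixed $r\ge1$, the hypothesis
\begin{equation}\label{eq:hyp}
\Dec_{k-1,r}(\cA_b(I))\la1\ \text{ for all blocks},\qquad k-\tfrac14\le s-r\le k .
\end{equation}

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:hyp}, and let $I_1,I_2\in\cP_2$ be nonadjacent. Fix $\eps\in(0,1)$, and let $b\to\infty$ with $kb\le\ell$. For any functions adapted to the intervals of $\cA_{kb}$,
\[
\int\frac{|F_1|^{2r}|F_2|^2}{G_{kb}}\la N_{\lceil\eps b\rceil}^{\,r}\Big(\sum_{I\in\cA_b(I_1)}\|F_I\|_{2r}^2\Big)^r .
\]
\end{lemma}
\begin{proof}
We may form the functions $G$ from the intervals inside $I_2$ only. Put
\[
\mathcal M(a,a'):=\sum_{I\in\cA_a(I_1)}\Big(\int|F_I|^{2r}\,G_{a'}/G_{kb}\Big)^{1/r}.
\]
We claim that
\begin{align}
\mathcal M(a,a')&\lesssim\mathcal M(a,ka)&&\text{if }a'\le ka\le kb,\label{eq:z1}\\
\mathcal M(a,ka)&\la\mathcal M(a'',ka)&&\text{if }a\le a''\le\min(b,ka/(k-1)).\label{eq:z2}
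\end{align}

For \eqref{eq:z1}, fix $I$ and let $v$ satisfy $Q_v(\xi)=(\xi-c_I)^{k-1}$. On lines parallel to $v$, the spectrum of $F_I$ lies in an interval of length $O(2^{-ka})$. By the uncertainty principle, we may therefore replace $G_{a'}$ by its average along $v$ against a rapidly decaying weight of length $2^{ka}$. The factor $1/G_{kb}$ is harmless, since it varies at most polynomially at that scale. As $|Q_v|\sim1$ on $I_2$, the functions $F_J$ with $J\in\cA_{ka}(I_2)$ are almost orthogonal for this average. So the average is $O(G_{ka})$.

For \eqref{eq:z2}, restrict to a hyperplane on which $x_k$ is constant. There each $F_J$ with $J\in\cA_{a''}(I)$ is adapted to $J$ in degree $k-1$. Since $(k-1)a''\le ka$, it remains so after multiplication by a band-limited cutoff to a ball of radius $2^{ka}$. The weight $G_{ka}/G_{kb}$ varies at most polynomially at this scale. Apply \eqref{eq:hyp} on each ball, and sum over balls and hyperplanes by Minkowski's inequality.

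Let $a_0:=\lceil\eps b\rceil$. By the triangle inequality, the integral in the lemma is $\lesssim(N_{a_0}\mathcal M(a_0,0))^r$. Alternating \eqref{eq:z1} and \eqref{eq:z2} a total of $O_\eps(1)$ times leads to $\mathcal M(b,kb)$.
\end{proof}

\begin{lemma}\label{lem:growth}
Consider a bilinear extremal sequence satisfying \eqref{eq:hyp}. Define $\gamma\in(0,1]$ by $k^\gamma=s-r-\min(\eta,1/2)$. Then
\[
H(t)\ge ct^\gamma-C_tH(0)\qquad(0<t\le1),
\]
where $c=1/(sk)$ and $C_t$ depends only on $t$, $k$, and the exponents.
\end{lemma}
\begin{proof}
Let $\kappa:=s-r$, $\ell_j:=\lfloor k^{-j}\ell\rfloor$, and $N_{\ell_j}\approx R^{h_j}$. Call $\psi$ admissible at step $j$ if there are functions $(\tilde F_I)_{I\in\cA_{\ell_j}}$ with $\|\tilde F_I\|_{2s}^2\la N_{\ell_j}^{-1-\eta}$, and a set $\tilde E$ with $\lambda^{2s}|\tilde E|\ga1$, on which
\[
|\tilde F_1|,|\tilde F_2|\gtrsim\lambda,\qquad \tilde G_{\ell_j}\la\lambda^2R^{-\psi}.
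\]
Let $\psi_j$ be the supremum of the admissible values. Then $\psi_j\le h_j$ by Cauchy--Schwarz, and $\psi_0\ge1/s$ by \eqref{eq:high} and Chebyshev's inequality.

Let $\psi$ be admissible at step $j$, and put $b:=\ell_{j+1}$. By (E1), the bound on the norms holds at scale $b$ too. Also $\tilde G_{kb}\lesssim\tilde G_{\ell_j}$, since $0\le\ell_j-kb<k$. Apply \eqref{eq:prune} at scale $b$, with $N_bA^2\sim\lambda^2R^{-\psi'}$. Let $E'\subseteq\tilde E$ be the set where the amplitudes above $A$ contribute at least half of $|\tilde F_1|$ or of $|\tilde F_2|$. Lemma~\ref{lem:lower}, applied to each side in turn, gives
\[
\lambda^{2r}R^\psi|E'|\la R^{rH(2\eps)}(N_bA^2)^{-\kappa}N_b^{-\eta s}.
\]
So $E'$ is negligible if $\kappa\psi'<\psi+\eta h_{j+1}-rH(2\eps)$. In that case the functions $\tilde F_I^{\le A}$ show that $\psi'$ is admissible at step $j+1$. Letting $\eps\to0$ and using $h_{j+1}\ge\psi_{j+1}$ and $h_{j+1}\ge0$, we get $k^\gamma\psi_{j+1}\ge\psi_j-rH(0)$. Iterate, and use $H(k^{-j})\ge h_j\ge\psi_j$.
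\end{proof}

Lemma~\ref{lem:growth} says nothing if all the branching occurs at scales $o(\ell)$. The next lemma shows that this cannot happen for every truncation.

\begin{lemma}\label{lem:lacunary}
No bilinear extremal sequence satisfies $\beta(u)=o(\beta(v))$ for all $0<u<v<1$.
\end{lemma}
\begin{proof}
Suppose that one does, and fix a large even $M$. Let $a:=\beta(i/M)$ and $b:=\beta((i+1)/M)$, where $1\le i<M/2$. For $I\in\cA_a$ put $g_I:=\sum_{J\in\cA_b(I)}|F_J|^2*w_b$. Split $|F_I|^2*w_a$ into the terms with $\operatorname{dist}(J,J')\le C2^{a-b}$ and the sum $h_I$ of the others. Since $N_{b-a}\approx N_b$, the first part is $\la g_I$. Also $|h_I|\la R^{1/M}g_I$.

After multiplication by a band-limited cutoff to a cube $B$ of side $2^b$, the function $h_I$ has spectrum in $S_{3I}$. Lemma~\ref{lem:sector}(b) and Young's inequality give, on $B$,
\[
\Big(\frac1{|B|}\int_BG_a^s\Big)^{1/s}\la G_b+R^{1/M}G_b^{1/s^*}\max_Ig_I^{1/s}\lesssim G_b+R^{s/M}\max_Ig_I .
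\]
Here $\|\max_Ig_I\|_s^s\la N_a^{1-s}$. Sum over the cubes in $\Omega:=\Omega_{\beta(1/2)}$, iterate in $i$, and finish with \eqref{eq:high2}. Together with \eqref{eq:L4} and $|F_1F_2|\lesssim N_aG_a$, this yields
\[
1\la\int_\Omega|F_1F_2|^s\lesssim N_a^{s-2}\int_\Omega G_a^s\la R^{i(s-2)/M-1/2}+R^{(s^2-i)/M}.
\]
This is false for $i>s^2$ and $M>2is$.
\end{proof}

\begin{proposition}\label{prop:profile}
If an extremal sequence satisfies \eqref{eq:hyp}, then $\eta=0$ and $s-r=k$, and a linear extremal sequence with the same exponents can be formed from its blocks. If every such linear sequence has slope $1$, then \eqref{eq:branch} holds.
\end{proposition}
\begin{proof}
We first show that, for every such sequence and every $a$ in the support of the measure $dH$,
\begin{equation}\label{eq:nogap}
H(a+t)-H(a)\ge c\,(1-H(a))\,t^\gamma\qquad(0<t\le1).
\end{equation}
We may assume that $H(a)<1$. For small $\eps$, choose $u$ with $H(a-\eps)<u<H(a+\eps)$ and $|u-H(a)|\le\eps$. Restrict at the scale $\beta(u)$ and make a bilinear reduction. The new sequence starts at a scale $(a'+o(1))\ell$ with $|a'-a|\le\eps$, and its profile on $[0,1]$ is $(H(a'+t(1-a'))-u)/(1-u)$. Lemma~\ref{lem:growth} gives
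\[
H(a+t+\eps)-u\ge c(1-u)t^\gamma-C_t(H(a+\eps)-u).
\]
Letting $\eps\to0$ proves \eqref{eq:nogap}. In particular, the support of $dH$ is an interval, possibly a single point.

Now make the given sequence bilinear. This does not affect \eqref{eq:branch}. For rational $v\in(0,1)$, let $H_v$ be the profile of the truncation at $\beta(v)$. If $H_v(0)=1$, then $\beta(u)=o(\beta(v))$ for all $u<v$. This cannot hold for all $v$ in an interval, since the corresponding block, made bilinear, would contradict Lemma~\ref{lem:lacunary}. So there are $v$ arbitrarily close to $1$ with $H_v(0)<1$.

For such $v$, the support of $dH_v$ contains $0$: either $H_v(0)>0$, or Lemma~\ref{lem:growth} applies with no error term. So the support is $[0,a_1]$ with $a_1>0$. At a point $a\in(0,a_1)$ where $H_v$ is differentiable, \eqref{eq:nogap} forces $\gamma=1$ and $H_v'(a)>0$. Hence $\eta=0$ and $s-r=k$.

Let $\vartheta$ be the slope of this truncation. Take its extremal blocks between the relative scales $a$ and $a+t$, and diagonalize as $t\to0$. This gives a linear extremal sequence of slope $\vartheta H_v'(a)$. If all these slopes are $1$, then $\vartheta>0$ and $H_v'=1/\vartheta$ almost everywhere on $[0,a_1]$. Since $N_{b+1}\le2N_b$, the function $H_v$ is Lipschitz on $\R$. Thus $H_v(t)=t/\vartheta$ on $[0,a_1]$, which is \eqref{eq:branch} below $v$.
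\end{proof}

\subsection{The parabola and induction on the degree}\label{sec:induction}

\begin{lemma}\label{lem:parabola}
If $k=2$, every linear extremal sequence with $s\to3$ has slope $1$.
\end{lemma}
\begin{proof}
Make the sequence bilinear, and put $b:=\lfloor\ell/2\rfloor$ and $N:=N_b$. For the cubes $B$ of $\Omega_b$, write $t_B:=\lambda^2/G_b(B)$ and $|E\cap B|=\theta_Bt_B^{-2}|B|$. Then $t_B\lesssim N$, and $\theta_B\lesssim1$ by \eqref{eq:L4}. By \eqref{eq:high2},
\[
1\la\sum_B|B|\,G_b(B)^s\,t_B^{s-2}\theta_B\la N^{-1}\max_Bt_B^{s-2}\theta_B .
\]
So some $B$ has $t_B\approx N$ and $\theta_B\approx1$. On $B$, the intervals $I$ with $|F_I|^2*w_b\ge R^\eps G_b/N$ contribute $\la R^{-\eps/2}\lambda$ to $F_1$ and $F_2$. Discard them, with $\eps\to0$ slowly. The remaining $F_I$ are $\la\lambda/N$ on $B$, with polynomial growth outside.

Expand $\int|F_1F_2|^4$ against a band-limited majorant of $B$. This integral is $\ga\lambda^8N^{-2}|B|$. Let $\Sigma_i$ consist of the points $\Gamma(c_I)$, $I\in\cA_b(I_i)$, rounded to $2^{-b}\mathbb Z^2$. The set $\Sigma_1+\Sigma_2$ has at most $N^2$ elements, each with $O(1)$ representations. The expansion shows that its additive energy is $\ga N^6$. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality \cite{TV}, it has a subset $\Sigma$ with $\#\Sigma\approx N^2$ and $\#(m\Sigma-m\Sigma)\la N^2$ for each fixed $m$. Here $m\Sigma$ is the $m$-fold sumset. The set $\Sigma$ contains a translate of a subset of $\Sigma_1$ with $\approx N$ elements. If the slope is less than $1$, this contradicts Proposition~\ref{prop:sumproduct}.
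\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Fix $k$, $\alpha$, and $s\ge3$. Let $\eta\le1$ be the supremum of $\limsup\log_R\Dec_{k,s}(\cA)$ over all sequences of families as in the theorem. It is attained, by diagonalization.

We claim that, if $\eta>0$, there is an $\alpha$-dimensional extremal sequence with exponents $(s,\eta)$. By \eqref{eq:level} and Section~\ref{sec:uniform}, we find a uniform family satisfying (E2). It has $\approx R$ elements and satisfies (E1), by the maximality of $\eta$. Apply \eqref{eq:prune} with $RA^2\sim\lambda^2R^{-\eta}$. By orthogonality, $\|\sum F_J^{>A}\|_2^2\la\lambda^{2-2s}R^{-\eta}$, so these parts can be discarded. The remaining functions have type $(0,CA^2)$. By Lemma~\ref{lem:sector}(a), truncating at $\beta(\eta)$ gives (E3). This proves the claim.

For $k=2$, the first part of \eqref{eq:hyp} holds with $r=1$, by Plancherel's theorem. So Proposition~\ref{prop:profile} gives $\eta=0$ for $s=3$. Let $\alpha<1$, and suppose that $\eta>0$ for exponents $s>3$ arbitrarily close to $3$. Diagonalization gives an $\alpha$-dimensional extremal sequence with $s\to3$. Proposition~\ref{prop:profile} then gives a linear one of slope at most $\alpha$, contrary to Lemma~\ref{lem:parabola}. This provides $\sigma(\alpha)$.

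For $k\ge3$ and $s=K+\sigma(\alpha)$, the theorem in degree $k-1$ gives \eqref{eq:hyp} with $r=s-k$. So $\eta=0$ by Proposition~\ref{prop:profile}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Hypothesis \eqref{eq:hyp} holds with $r=K-k$. It therefore suffices to exclude linear extremal sequences with $s=K$ and slope less than $1$. For $k=2$, this is Lemma~\ref{lem:parabola}. For $k\ge3$, such a sequence is $\alpha$-dimensional for some $\alpha<1$. It then satisfies \eqref{eq:hyp} with $r=K-k+\sigma(\alpha)$, contrary to the conclusion $s-r=k$ of Proposition~\ref{prop:profile}.
\end{proof}

\section{Large values}\label{sec:large}

From now on $s=K$, and all depths are at most $L$. Put
\[
\Delta:=\log\max_{j\le L}\Dec_{k,K}(\cP_j).
\]
The unit is $R=2^n$, where $n/\log L\to\infty$.

\subsection{Configurations}
A \emph{configuration} $\sC$ consists of a family $\cA$ of depth $j$ with $N$ elements, functions $F_J=f_J^A$ of a common amplitude $A$, a common upper bound $\rho$ for the numbers $\rho_J^A$ of the $f_J$, a level $\lambda$, and a set $E\subseteq\{|F|\ge\lambda\}$ of positive measure. We associate with it
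\[
\Lambda:=\log\frac{\lambda^p|E|}{(NA^2)^K\rho},\qquad d:=2\log\frac{NA}{\lambda},\qquad e:=j-\log N .
\]
Thus $\Lambda$ is the loss in decoupling. The number $d\ge-C$ measures the failure of constructive interference, and $e\ge0$ measures how many intervals are missing. We will always have $d=O(L)$. The definition of $\Delta$, orthogonality in $L^2$, and Theorem~\ref{thm:few} give, respectively,
\begin{gather}
\Lambda\le K\Delta+C,\qquad\Lambda\le(K-1)(\log N-d)+C,\label{eq:trivial}\\
\Lambda\le o(n)\quad\text{if }\log N=O(n).\label{eq:few}
\end{gather}

\begin{lemma}[Splitting]\label{lem:split}
Given $\sC$ and a scale $b\le j$, there are an upper configuration $\sC^+$ of depth $b$, a lower configuration $\sC^-$ of depth $j-b$, and a number $\zeta$ such that, up to errors $O(\log L)$,
\[
\Lambda+\zeta\le\Lambda^++\Lambda^-,\qquad d=d^++d^-+2\zeta,\qquad 0\le e^++e^--e=\log\frac N{N^+N^-}\le\zeta .
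\]
\end{lemma}
\begin{proof}
Pigeonhole the dyadic size of $\#\cA(I)$ for $I\in\cA_b$, which leaves $N^+$ intervals. Put $f_I:=F_I$, and pigeonhole an amplitude $A^+$ between $c\lambda/N^+$ and $CNA$. This gives $\sC^+$, with $\lambda^+=L^{-C}\lambda$, $E^+\subseteq E$, $|E^+|\ge L^{-C}|E|$, and $\rho^+:=\max_I\rho_I^{A^+}$. For a maximizing $I$, \eqref{eq:packets} gives a level $\lambda^-\gtrsim A^+$ such that $E^-:=\{|F_I|\ge\lambda^-\}$ satisfies $(\lambda^-)^2|E^-|\ge L^{-C}(A^+)^2\rho^+$. Rescaling $I$ gives $\sC^-$. The claims hold with $\zeta:=\log(N/(N^+N^-))+\log(\lambda^-/A^+)$.
\end{proof}

A splitting is \emph{tight} if $\Lambda$, $\Lambda^\pm$, and $\zeta$ are all $o(n)$. This happens whenever $\Lambda\ge-o(n)$ and $\Lambda^\pm\le o(n)$. In a tight splitting, $d$, $e$, and $\log N$ are additive up to $o(n)$, and $\lambda^-\approx A^+$.

Call $\sC$ \emph{oscillating} if every $f_J$ has type $(m,\tau)$ with $m\la A^2\rho^{1/K}$ and $\tau\la(\lambda/N)^2$. In a tight splitting of an oscillating configuration, $\sC^-$ is oscillating, because $\lambda^-/N^-\gtrsim\lambda/N$. If $\log N^-=O(n)$, then so is $\sC^+$. This follows from Lemma~\ref{lem:sector}(a) and Theorem~\ref{thm:few}, because $N^+(A^+)^2(\rho^+)^{1/K}\approx NA^2\rho^{1/K}$.

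\subsection{A local estimate}
Let $\bar e$ be the maximum of $\log(\#\cA(I)/(|I|N))$ over the dyadic intervals $I$ with $\#\cA(I)\ge L^{-C}2^{-d/2}N$. Clearly $\bar e\le e$. Put $q:=K-3/4$.

\begin{lemma}\label{lem:ball}
A $1$-separated subset of $\{|F|\ge\lambda\}$ in a ball of radius $O(2^j)$ has at most $L^C2^{q(d+e)+3\bar e/4}$ elements.
\end{lemma}
\begin{proof}
Let $\nu_1,\nu_2$ be smooth measures on two separated arcs of $\Gamma$. Then $\nu_1*\nu_2$ gives mass $O(t^2)$ to balls of radius $t$. For $x\ne0$, the maximal orders of vanishing $m_1,m_2$ of $Q_x$ on the two arcs satisfy $m_1+m_2\le k-1$, so that $\frac1{m_1+1}+\frac1{m_2+1}\ge\frac4{k+1}$. By van der Corput's lemma and compactness, $|\widehat{\nu_1*\nu_2}(x)|\lesssim|x|^{-4/(k+1)}$.

A measure on $\R^k$ with ball growth $t^{\alpha}$ and Fourier decay $|x|^{-\theta}$ has an $L^2\to L^q$ extension estimate for $q>2+2(k-\alpha)/\theta$, by \cite{Moc}. Here this threshold is $K-k+1$, which is less than our $q$. Let $\mathcal E_I$ be the extension operator for the arc over $I$. After rescaling, for $I_1,I_2\in\cP_a$ as in Lemma~\ref{lem:bilinear},
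\[
\|\mathcal E_{I_1}g_1\cdot\mathcal E_{I_2}g_2\|_q^q\lesssim2^{3a/4}\|g_1\|_2^q\|g_2\|_2^q .
\]

Let $\psi$ be a band-limited cutoff to the ball. The Fourier transform of $\psi F_J$ is $O(2^{kj}A)$, and is supported within $O(2^{-j})$ of $\Gamma(c_J)$. So $\psi F_I$ is an average of modulations of functions $\mathcal E_Ig$ with $\|g\|_2^2\lesssim2^jA^2\#\cA(I)$. Since $\psi^2F_{I_1}F_{I_2}$ has bounded spectrum, the number of our points to which Lemma~\ref{lem:bilinear} assigns the pair $I_1,I_2$ is at most
\[
L^C2^{q(d+e)}2^{3a/4}\max_i(\#\cA(I_i)/N)^q .
\]
Only intervals allowed in the definition of $\bar e$ can occur. Summing over pairs, with $q-3/4\ge1$, gives the claim. If the first alternative of Lemma~\ref{lem:bilinear} occurs, then $\lambda\lesssim A$ and $\bar e=e$. The asserted bound is then $\gtrsim2^{Kj}$ and is trivial.
\end{proof}

\subsection{Constructive interference}
We use two known consequences of \cite{BDG}.

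\emph{Refined decoupling} \cite[Theorem 2.1]{CLPY}. Let $F$ be a sum of wave packets $F_T$, where the planks $T$ are translates of $T_J$, $J\in\cP_j$, meeting a ball of radius $2^{kj}$. Let $Y$ be a union of cubes of side $2^j$, each lying in at most $\mu_0\ge1$ of the planks $2^{\eps j}T$. Then
\[
\int_Y|F|^p\lesssim_\eps2^{C\eps j}\mu_0^{K-1}\sum_T\|F_T\|_p^p .
\]

\emph{Cone decoupling} (see \cite{BGHS} and the argument of \cite[Section 8]{BD}). For $J\in\cP_j$, let $g_J$ have spectrum in $\{\sum_it_i\partial^i\Gamma(c_J):|t_1|\sim1,\ |t_i|\lesssim|J|^{i-1}\}$. Then
\[
\Big\|\sum_Jg_J\Big\|_{k(k-1)}\lesssim_\eps2^{(1/2+\eps)j}\max_J\|g_J\|_{k(k-1)} .
\]

We say that a scale $b$ has \emph{time} $t$ if $N_b\la2^t$ and $\#\cA(I)\la2^{-t}N$ for all $I\in\cA_b$.

\begin{proposition}\label{prop:rigid}
Let $\sC$ be oscillating, with $\log N=O(n)$ and $\Lambda\ge-o(n)$.
\begin{enumerate}
\item[(i)] If $b,b'$ have times $t,t'\in[\eps n,\log N-\eps n]$, with $\eps>0$ fixed, then $b'-b=t'-t+o(n)$.
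\item[(ii)] We have $d=o(n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $\log N=o(n)$, use \eqref{eq:trivial}. Otherwise we may take $n=\log N$. Pigeonhole a class as in Section~\ref{sec:uniform}. By \eqref{eq:few}, it has $\approx N$ elements. After normalization it is extremal with exponents $(K,0)$, and (i) follows from Theorem~\ref{thm:branch}.

For (ii), fix a small $\eps$. Split at $\beta(\eps)$, and then split the lower part at $\beta(1-\eps)$. Split the resulting upper part at $\beta(1-2\eps)$ into $\sC^+$ and $\sC^-$. These splittings are tight by \eqref{eq:few}, all parts are oscillating, and $e^\pm=o(n)$ by (i). Three of the four parts have $\approx2^{\eps n}$ intervals. So \eqref{eq:trivial} gives $d\le d^++3\eps n+o(n)$, and it suffices to prove $d^+\le C\eps n+o(n)$.

For either of $\sC^\pm$, let $\mu_J$ be a function with spectrum in $T_J^\circ$ that is comparable to $\sum_z(1+\|x-z\|_J)^{-20k}$, the sum being over the packets of $F_J$. Put $\mu:=\sum\mu_J$. By the definition of amplitude,
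\begin{equation}\label{eq:mu}
A^2\mu_J\lesssim|f_J|^2*\phi_J .
\end{equation}
The depth is $O(n)$. Refined decoupling, summed over balls and Schwartz tails, therefore gives $\int_{\mu\le\mu_0}|F|^p\la\mu_0^{K-1}NA^p\rho$ for $\mu_0\ge1$. Since $\Lambda=o(n)$, we conclude that $\mu\ga N$ on at least half of $E$.

Consider $\sC^-$. By \eqref{eq:mu} and Lemma~\ref{lem:sector}(b), we have $A^2\mu\le h+2^{o(n)}\lambda^2/N$, where $\|h\|_K\la N^{-1/K}\lambda^2|E|^{1/K}$. Chebyshev's inequality now gives $NA^2\la N^{-1/K}\lambda^2$. That is,
\begin{equation}\label{eq:drop}
N^-(A^-)^2\la2^{-\eps n/K}(A^+)^2 .
\end{equation}

Now consider $\sC^+$, and omit its superscript. Each $f_I$ is a sum of $O(N^-)$ functions of size $O(A^-)$, adapted to intervals of scale $j':=j+j^-$. Let $\varphi$ be a Schwartz kernel in the variable $x_1$, at scale $2^{j'}$, whose Fourier transform is $1$ for $|\omega_1|\le2^{-j'}$. Local orthogonality gives $|f_I|^2*|\varphi|\lesssim N^-(A^-)^2$. By \eqref{eq:mu} and \eqref{eq:drop}, $|\mu*\varphi|\la2^{-\eps n/K}N$ everywhere. So half of $E$ is covered by cubes of side $2^j$ on which $\mu-\mu*\varphi\ga N$.

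The spectrum of $\mu_I-\mu_I*\varphi$ lies in $T_I^\circ\cap\{|\omega_1|\ge2^{-j'}\}$. Each dyadic piece in $|\omega_1|$ lies in a dilate of the cone plank of the ancestor of $I$ at scale $j-j^-$. Since $j^-\le2\eps n$ and $2^j\approx N$, cone decoupling and the triangle inequality give
\[
\int|\mu-\mu*\varphi|^{k(k-1)}\la2^{C\eps n}N^{K-k}\rho .
\]
Hence the number of cubes is $\la2^{C\eps n}N^{-K}\rho$. By Lemma~\ref{lem:ball}, $|E|\la2^{C\eps n+qd}N^{-K}\rho$. On the other hand, $\Lambda=o(n)$ means that $|E|\approx2^{Kd}N^{-K}\rho$. As $K-q=3/4$, we obtain $d^+\le C\eps n+o(n)$.
\end{proof}

\subsection{Long ranges of scales}
The next estimate places no upper bound on $j/n$.

\begin{lemma}\label{lem:long}
There is a constant $C_0$ with the following property. Suppose that $\Delta\le n$ and $d+e\le n$, and split $\sC$ at a scale $b\le j-C_0n$. Then
\[
\Lambda^+\le K(d+e-d^+-e^+)-\tfrac14d-\tfrac34(e-\bar e)+O(\log L).
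\]
\end{lemma}
\begin{proof}
Let $X$ be a maximal $1$-separated subset of $E^+$. The function of $\sC^+$ is $\sum_I\chi_I\sum_{J\subseteq I}F_J$, where $\chi_I$ is the sum of $\chi_{I,z}$ over the packets of amplitude $A^+$. Call these packets coarse, and those of the $F_J$ fine. A point $x$ is \emph{near} a packet $z$ if their distance, in the norm of the corresponding interval, is at most $2^n$. The constants $C$ below do not depend on $C_0$.

Call a fine packet $z\in Z_J$ \emph{heavy} if more than $M$ points $y\in X$ satisfy $\|y-z\|_J\le2^{n+1}$, and \emph{light} otherwise. Each $J$ has $O(2^{kn}\#X/M)$ heavy packets. Decouple twice, using the definition of $\Delta$. The $p$-th power of the $L^p$ norm of the contribution of the heavy packets is then
\[
\lesssim2^{2K\Delta+kn}(2^jNA^2)^K\#X/M\le2^{Cn}(\lambda^+)^p\,\#X/M .
\]
Choose $M=2^{C'n}$ with $C'$ large. As this function has bounded spectrum, it is at most $\lambda^+/2$ at half of the points of $X$. Fix one of these points $x$. Let $\Theta$ be the union of those $J$ for which $x$ is near a light packet of $J$, and also near a coarse packet of the ancestor $I$ of $J$. The other $J$ contribute only Schwartz tails. So $\Theta$ consists of $\gtrsim\lambda^+/A$ intervals, and $|\Theta|\ge2^{-Cn}$.

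Call $y\in X$ \emph{far} if $\sup_{[0,1]}|Q_{y-x}|>2^j$. Call $I\in\cP_b$ \emph{bad} if $\|y-x\|_I\le2^{n+1}$ for some far $y$. We claim that the bad intervals cover at most half of $\Theta$.

Such an $I$ lies in a component $V$ of $\{\xi\in[0,1]:|Q_{y-x}(\xi)|\le2^j\}$, and $\sup_V|Q_{y-x}|=2^j$. Consider all pairs $(y,V)$ arising in this way. By the sublevel set estimate for polynomials, the bad intervals belonging to $(y,V)$ have total length $\lesssim2^{(n+b-j)/k}|V|$. Since $|V|\ge2^{-b}$, we have $\|y-x\|_J\lesssim1$ for every $J\in\cP_j$ meeting $V$. By lightness, almost every point of $\Theta$ therefore lies in $V$ for at most $M$ pairs.

The intervals $V$ with $|\Theta\cap V|\le|\Theta||V|/10$ cover at most a fifth of $\Theta$, as one sees from a subcover of overlap two. The remaining pairs satisfy
\[
\sum|V|\le10|\Theta|^{-1}\sum|\Theta\cap V|\le10M .
\]
Their bad intervals have total length $\lesssim2^{(1-C_0)n/k}M$. This proves the claim if $C_0$ is large.

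Consequently $x$ is near at least $c\lambda^+/(AN^-)\ge L^{-C}2^{-d/2}N^+$ coarse packets whose intervals are not bad. All points of $X$ near such a packet lie within $O(2^j)$ of $x$, and their number is bounded by Lemma~\ref{lem:ball}. There are $O(N^+2^{-Kb}\rho^+)$ coarse packets in total. Double counting gives
\[
|E^+|\lesssim\#X\le L^C\,2^{d/2+q(d+e)+3\bar e/4}\,2^{-Kb}\rho^+ .
\]
Since $2^{\Lambda^+}=2^{-K(d^++e^+)}2^{Kb}|E^+|/\rho^+$, this is the assertion.
\end{proof}

\begin{corollary}\label{cor:long}
If $\Delta=O(n)$ and $d+e=O(n)$, then $\Lambda\le o(n)$.
\end{corollary}
\begin{proof}
Fix $M$. Split off $M$ successive lower parts of depth $\lceil Cn\rceil$, where $C$ is large but independent of $M$. If the depth does not allow this, use \eqref{eq:few}. By \eqref{eq:few}, every upper part has loss at least $\Lambda-o(n)$. Along the upper parts, $d+e$ is nonincreasing up to $o(n)$. So at some step it decreases by at most $O(n/M)$. Lemma~\ref{lem:long} at that step gives $\Lambda\le O(n/M)+o(n)$.
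\end{proof}

\section{Bootstrap and conclusion}\label{sec:boot}

We first record how near extremizers produce oscillating configurations.

\begin{lemma}\label{lem:start}
Suppose that $\Lambda\ge K\Delta-o(n)$. Consider a splitting with $\Lambda^+\le o(n)$ and $\log N^+\le\log N-d+o(n)$. Then $\Lambda^+$ and $\zeta$ are $o(n)$, $\Lambda^-\ge K\Delta-o(n)$, the configuration $\sC^+$ is oscillating, and
\begin{equation}\label{eq:rest}
\Delta\le(\log N-d)-\log N^++d^++o(n).
\end{equation}
\end{lemma}
\begin{proof}
The claims about $\Lambda^\pm$ and $\zeta$ follow from Lemma~\ref{lem:split} and $\Lambda^-\le K\Delta+C$. The second bound in \eqref{eq:trivial} for $\sC^-$ then gives \eqref{eq:rest}. Each $F_J$ has type $(0,CA^2)$. By Lemma~\ref{lem:sector}(a), each $f_I$ has type $(m,\tau)$ with
\[
m\lesssim2^\Delta N^-A^2\rho^{1/K}\approx(A^+)^2(\rho^+)^{1/K},\qquad
\tau\lesssim NA^2/N^+\la(\lambda/N^+)^2 .\qedhere
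\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, then $\Delta/\log L\to\infty$ along a sequence. Take a level set as in \eqref{eq:level}. Pigeonhole an amplitude between $c\lambda/N$ and $2^L\lambda$, discarding the larger ones by \eqref{eq:prune} with $r=2$. This gives a configuration $\sC_*$ with $\Lambda_*\ge K\Delta-O(\log L)$. Put $\Psi:=\log N_*-\max(d_*,0)$. By \eqref{eq:trivial}, $\Psi\ge\Delta$.

Let $b_J(t)$ be as in Section~\ref{sec:uniform}, for the family of $\sC_*$. By pigeonholing, we may assume that the least integer $t_0\ge0$ with
\[
b_J(\Psi-t_0)-b_J(t_0)\le\Psi
\]
does not depend on $J$. Put $n_0:=\max(\Delta,t_0)\le\Psi$. We will show that $\Delta$ and $t_0$ are both $o(n_0)$, which is absurd.

We may also assume that $b_J(t)=b(t)$ is independent of $J$ whenever $t$ or $\Psi-t$ is a fixed rational multiple of $n_0$ or $\Psi$. By diagonalization and \eqref{eq:trivial}, these reductions change $\Lambda_*$, $\log N_*$, and $d_*$ by $o(\Delta)$. Below, all scales are measured in the original interval $[0,1]$.

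\emph{Step 1: the coarse scales.} Split $\sC_*$ at $b(t)$, where $t\ge n_0$ is one of these values, and take $n=t$. Then $N^+\lesssim2^t$ and $N^-\la2^{-t}N_*$. By \eqref{eq:few}, Lemma~\ref{lem:start} applies. So $N^+\approx2^t$, and Proposition~\ref{prop:rigid} applies to $\sC^+$, in which $b(t')$ has time $t'$.

For $t=\Psi$, part (i) of the proposition gives $t_0=o(\Psi)$. Part (ii) and \eqref{eq:rest} give $\Delta=o(\Psi)$. Thus $n_0=o(\Psi)$. Taking for $t$ large multiples of $n_0$ gives
\begin{equation}\label{eq:top}
b(un_0)-b(n_0)=(u-1+o(1))n_0\qquad(u\in\mathbb Q,\ u>0).
\end{equation}
Finally, for $t=n_0$ the lower part $\sC_{**}$ satisfies
\[
\Lambda_{**}\ge K\Delta-o(n_0),\qquad\log N_{**}=\log N_*-n_0+o(n_0),\qquad d_{**}=d_*+o(n_0).
\]

\emph{Step 2: the fine scales.} Split $\sC_{**}$ at $b(\Psi)$, and call the upper part $\sC_0$. By Lemma~\ref{lem:split} and \eqref{eq:trivial}, we have $\Lambda_0\ge-o(n_0)$ and $\zeta=O(n_0)$. Hence
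\[
\Psi-O(n_0)\le\log N_0\le\Psi-n_0+1 ,
\]
where $N_0$ is the number of intervals of $\sC_0$. Lemma~\ref{lem:start} and Proposition~\ref{prop:rigid}, with $n=\Psi$, show that $d_0=o(\Psi)$. From now on let
\[
n:=\max(n_0,d_0)=o(\Psi).
\]

Split $\sC_0$ at $b(\Psi-un_0)$, with $u\ge1$ fixed. Again $\zeta=O(n_0)$, and $\log N^-=O(n_0)$. The upper part has depth at most $\Psi$, by the definition of $t_0$. So $e^+=O(n_0)$ and $d^+=O(n)$. By \eqref{eq:few} and Corollary~\ref{cor:long}, this splitting is tight. In particular $\Lambda_0=o(n)$, and Lemma~\ref{lem:start} applies to the splitting of $\sC_{**}$ with our present $n$. Thus $\sC_0$ is oscillating, $N_0\approx2^{\Psi-n_0}$, and
\begin{equation}\label{eq:Delta}
\Delta\le d_0+o(n).
\end{equation}
Proposition~\ref{prop:rigid} now applies to the lower parts of $\sC_0$ just constructed. They have $d^-=o(n)$. If $n\sim n_0$, then also
\begin{equation}\label{eq:bottom}
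b(\Psi-n_0)-b(\Psi-un_0)=(u-1+o(1))n_0\qquad(u\in\mathbb Q,\ u>0).
\end{equation}

\emph{Step 3: the scales in between.} Let $\sC_1$ be the upper part of $\sC_0$ for $u=1$. It extends from $b(n_0)$ to $b(\Psi-n_0)$, has $\approx2^{\Psi-2n_0}$ intervals, and is oscillating. Moreover,
\[
\Lambda_1=o(n),\qquad d_1=d_0+o(n),\qquad e_1=O(n_0).
\]
Split off from $\sC_1$ a lower part of depth $\lceil Cn\rceil$, with $C$ large. This splitting is tight by \eqref{eq:few} and Corollary~\ref{cor:long}. So $d^-=o(n)$ by Proposition~\ref{prop:rigid}.

We claim that $e^-$ and $\bar e_1$ are at most $o(n)$. If $n_0=o(n)$, both are at most $e_1+o(n)$. Suppose that $n\sim n_0$. Then \eqref{eq:bottom} gives $N^+\la2^{\Psi-2n_0-Cn}$, so that $N^-\ga2^{Cn}$ and $e^-=o(n)$. By \eqref{eq:top}, an interval containing a proportion $2^{-t}$ of the family of $\sC_1$, with $t=O(n)$, has scale at most $b(n_0)+t+o(n)$. This gives $\bar e_1\le o(n)$.

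Lemma~\ref{lem:long} now reads
\[
-o(n)\le\Lambda^+\le-\tfrac14d_1-\tfrac34e_1+o(n).
\]
So $d_1$ and $e_1$ are $o(n)$. Hence $d_0=o(n)$, which forces $n=n_0$. By \eqref{eq:Delta}, $\Delta=o(n_0)$. Combining $e_1=o(n_0)$ with \eqref{eq:top} and \eqref{eq:bottom}, we obtain for every rational $\eps>0$
\[
b(\Psi-\eps n_0)-b(\eps n_0)=\Psi-2\eps n_0+o(n_0)\le\Psi .
\]
Thus $t_0=o(n_0)$ as well. This contradiction completes the proof.
\end{proof}

\appendix
\section{A sum-product estimate on the parabola}

Here $k=2$, the unit is $N\to\infty$, and $|Z|_\delta$ is the $\delta$-covering number of $Z$. We need to allow $N=\delta^{-o(1)}$, so estimates with $\delta^{-\eps}$ losses do not suffice. The last step of the proof is the gap argument of \cite{GKZ}.

\begin{proposition}\label{prop:sumproduct}
Let $N\le\delta^{-\alpha}$ with $\alpha<1$ fixed. There is no sequence of $\delta$-separated sets $\Xi\subseteq[0,1]$ with $\#\Xi\approx N$ such that
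\[
|\Xi\cap B(\xi,\delta^u)|_{\delta^v}\la N^{v-u}\qquad(\xi\in\R,\ 0\le u\le v\le1),
\]
and such that the sumsets $P_m:=m\Gamma(\Xi)-m\Gamma(\Xi)$ satisfy $|P_m|_\delta\la N^2$ for each fixed $m$.
\end{proposition}

\begin{proof}
Suppose that there is one. All but a proportion $o(1)$ of the points $\xi\in\Xi$ are \emph{typical}, meaning that $\#(\Xi\cap B(\xi,\delta^u))\approx N^{1-u}$ for all $u\in[0,1]$. Choose intervals $I_1,I_2,I_3$ at mutual distances $\delta^{o(1)}$, each containing $\approx N$ typical points. Fix typical $\xi_1\in I_1$ and $\xi_2\in I_2$.

\emph{Step 1.} Near $I_1\times I_2$, the map $(\xi,\xi')\mapsto\Gamma(\xi)+\Gamma(\xi')$ contracts distances by at most a factor $\delta^{o(1)}$. Hence $|P_2|_{\delta^{1/2}}\ga N$. Using the points near $\xi_1$ and $\xi_2$, we also get $|P_2\cap B(0,C\delta^u)|_\delta\ga N^{2-2u}$. Add separated subsets of these two sets and of $P:=P_3\cap B(0,C\delta^{1/2})$, and compare with the bound for $P_7$. This gives
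\begin{equation}\label{eq:window}
|P|_{\delta^u}\la N^{2u-1}\qquad(1/2<u<1).
\end{equation}

Put $\rho:=\delta^{1/2}$ and $n:=N^{1/2}$. Call $Z\subseteq\R$ \emph{thin} if $|Z|_{\rho^v}\la n^v$ for every fixed $v\in(0,1)$, and \emph{thick} if the reverse inequalities hold. Both properties are unaffected by dilations by $\rho^{o(1)}$. For typical $\xi$, the set $Y_\xi:=\rho^{-1}(\Xi-\xi)\cap[-1,1]$ is thick. By Taylor's formula, for typical $\xi\in I_3$,
\[
Y_{\xi_1}\Gamma'(\xi_1)+Y_{\xi_2}\Gamma'(\xi_2)+Y_\xi\Gamma'(\xi)\subseteq\rho^{-1}P+O(\rho).
\]
Project along $\Gamma'(\xi)$. Every fiber of the left side contains a copy of $Y_\xi$. So \eqref{eq:window} shows that $(\xi_1-\xi)Y_{\xi_1}+(\xi_2-\xi)Y_{\xi_2}$ is thin.

Let $Y:=Y_{\xi_2}$. Let $\cR$ be the set of the ratios $(\xi_2-\xi)/(\xi_1-\xi)$, divided by one of them. Its elements have size $\rho^{o(1)}$, it contains $1$, and each of its subsets with $\approx N$ elements is thick. By the Pl\"unnecke--Ruzsa inequality, every sum $\sum_i\pm r_iY$ with boundedly many $r_i\in\cR$ is thin, uniformly in the $r_i$.

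\emph{Step 2.} Let $Y'$ be a maximal $\rho^{1/2}$-separated subset of $Y$. For $r\in\cR$, the set $Y+rY$ is thin. By Cauchy--Schwarz, a proportion $\ga1$ of the pairs $y,y'\in Y'$ therefore satisfy $r(y-y')\in Y-Y+O(\rho^{1/2})$. The pairs with $|y-y'|\le\rho^\eps$ form a proportion $\la n^{-\eps}$. By pigeonholing, there are a number $\theta$ with $|\theta|=\rho^{o(1)}$ and a thick set $W\subseteq\cR$ such that $\theta W\subseteq Y-Y+O(\rho^{1/2})$. Consequently
\begin{equation}\label{eq:ring}
\Big|\sum_i\pm r_iW\Big|_{\rho^v}\la n^v\qquad(r_i\in\cR,\ 0<v<1/2).
\end{equation}

\emph{Step 3.} Replace $(\rho,n)$ by $(\rho^{1/4},n^{1/4})$, so that \eqref{eq:ring} holds for $0<v<2$. Fix $\gamma>0$ with $\alpha(1+2\gamma)<1-\gamma$. Choose a $\rho^\gamma$-separated set $W_1\subseteq W$ with $\approx n^\gamma$ elements, and a $\rho$-separated set $W_2\subseteq W$ with $\approx n$ elements. Let
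\[
\mathcal Q:=\Big\{\frac{a-a'}{b-b'}:a,a'\in W_2,\ b\ne b'\in W_1\Big\},\qquad\tau:=\rho^{1-\gamma}.
\]
By \eqref{eq:ring} for $W-W$, the $2\tau$-neighborhood of $\mathcal Q$ has measure $\la n^{1+2\gamma}\tau$, so it does not cover $[0,1]$.

There is therefore $x\in\mathcal Q\cap[-2,2]$ such that $z=x/2$ or $z=(x+1)/2$ is at distance more than $\tau$ from $\mathcal Q$. Otherwise, starting from $0\in\mathcal Q$, induction would place every dyadic rational in $[0,1)$ within $2\tau$ of $\mathcal Q$. For this $z$, the set $W_2+zW_1$ consists of $\approx n^{1+\gamma}$ points that are $\rho$-separated.

Write $z=z_1/z_2$, where $z_2=2(b-b')$, and $z_1$ is $a-a'$ or $a-a'+b-b'$. Then $|z_2|=\rho^{u+o(1)}$ for some $u\in[0,\gamma]$. The set $z_2W_2+z_1W_1$ is $\rho^{1+u+o(1)}$-separated and has diameter at most $\rho^{u-o(1)}$. Add to it a subset of $W$ with $\ga n^u$ elements, separated by twice this diameter. This gives
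\[
|W+z_2W+z_1W|_{\rho^{1+u+\gamma/2}}\ga n^{1+u+\gamma}.
\]
We may assume that $\gamma<1/2$, and then this contradicts \eqref{eq:ring}.
\end{proof}

\end{document}
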